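\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\qedbox}{{\hfill $\Box$ \medskip}}

\title{The number of edges in 4-critical and 5-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_k(n)$ be the largest number of edges in a $k$-critical graph on
$n$ vertices. Since 1970 the best lower bounds on $f_4(n)/n^2$ and
$f_5(n)/n^2$ have been Toft's constants $1/16$ and $4/31$. We show that
neither constant is optimal, by raising them to $1/14$ and $2/13$. We
also prove that $f_4(n)\le(1/7+o(1))n^2$, which improves the bound
$0.164n^2$ of Luo, Ma and Yang. Consequently $f_4(n)<f_5(n)$ for all
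large $n$, which answers a question of the same authors.

\bigskip\noindent\textbf{Keywords: color-critical graphs, Toft graph,
extremal problems, odd cycles}
\end{abstract}

\section{Introduction}

Let $k\ge4$ be an integer. A graph is \emph{$k$-critical} if its
chromatic number is $k$ and each of its proper subgraphs is
$(k-1)$-colorable. Every graph that is not $(k-1)$-colorable has a
$k$-critical subgraph, so these graphs are the minimal obstructions to
coloring with $k-1$ colors. We write $f_k(n)$ for the largest number of
edges in a $k$-critical graph on $n$ vertices.

Erd\H{o}s asked in 1949 how dense such an obstruction can be (see
\cite{CG} and \cite[Chapter~5]{JT}):

\begin{question}\label{q:erdos}
What is the asymptotic behavior of $f_k(n)/n^2$ as $n\to\infty$?
\end{question}

Dirac \cite{Dirac} observed that the join of two odd cycles is
$6$-critical, which gives about $n^2/4$ edges for $k=6$. Toft
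\cite{Toft} proved in 1970 that $f_k(n)$ is quadratic for every $k\ge4$.
In the two smallest cases his constructions give
\[
f_4(n)\ge\left(\frac1{16}-o(1)\right)n^2
\qquad\mbox{and}\qquad
f_5(n)\ge\left(\frac4{31}-o(1)\right)n^2 .
\]
The first of these comes from the \emph{Toft graph}, a complete
bipartite graph in which each side is matched to an odd cycle of its
own. Pegden \cite{Pegden} later reached the same two densities with
triangle-free graphs. In the other direction, Stiebitz \cite{Stiebitz}
showed in 1987 that $f_4(n)<n^2/4$ for large $n$, and Luo, Ma and Yang
\cite{LMY} lowered this to $0.164n^2$.

As is pointed out in \cite{LMY}, no construction had improved on Toft's
constants, and to our knowledge this is still so for $k=4$ and $k=5$.
This leaves open a basic part of Question~\ref{q:erdos}:

\begin{question}\label{q:toft}
Are Toft's constructions asymptotically optimal for $k=4$ and $k=5$?
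\end{question}

Since $4/31<0.164$, the known bounds do not even separate the two cases.
Luo, Ma and Yang \cite{LMY} raised the following problem:

\begin{question}\label{q:lmy}
Does $f_4(n)<f_5(n)$ hold for all sufficiently large $n$?
\end{question}

We settle Questions~\ref{q:toft} and~\ref{q:lmy}. The answer to the
first is negative for both values of $k$.

\begin{theorem}\label{main1}
There are $4$-critical graphs of every large order $n$ with at least
$\frac1{14}n^2-O(n^{5/3})$ edges.
\end{theorem}

\begin{theorem}\label{main2}
There are $5$-critical graphs of every large order $n$ with at least
$\frac2{13}n^2-O(n^{5/3})$ edges.
\end{theorem}

Our third result shows that the constant in Theorem~\ref{main1} is
within a factor of two of the truth.

\begin{theorem}\label{main3}
For every $\epsilon>0$ there is an $n_0$ such that every $4$-critical
graph on $n\ge n_0$ vertices has at most
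$\left(\frac17+\epsilon\right)n^2$ edges.
\end{theorem}

As $\frac2{13}-\frac17=\frac1{91}$, Theorems~\ref{main2}
and~\ref{main3} together answer Question~\ref{q:lmy} affirmatively.

\begin{corollary}
We have $f_5(n)-f_4(n)\ge\left(\frac1{91}-o(1)\right)n^2$.
\end{corollary}

Question~\ref{q:erdos} itself remains open for these values of $k$: we
neither determine the limit of $f_4(n)/n^2$ nor show that it exists.
Nor do we bring the upper bound below $\frac4{31}n^2$, which was the
route to Question~\ref{q:lmy} proposed in \cite{LMY}.

Our arguments loosely resemble an idea from the work of Ferber, Glebov,
Krivelevich, Liu, Palmer, Valla and Vizer \cite{FGKLPVV} on
Maker-Breaker games. To obtain an odd cycle that survives an adversary,
they find in a dense graph a highly connected bipartite subgraph,
together with an edge inside one of its sides. The $2$-coloring of such
a subgraph is rigid, so one misplaced edge is decisive. A similar
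rigidity appears here in both directions, although we invoke none of their lemmas.
For the upper bound, note that a $3$-coloring of $G-uv$ has only two
colors available on the neighbors of $u$ and $v$. For almost every edge
$uv$, the bipartite graph between the two neighborhoods is connected
robustly enough to be colored according to its sides, up to a few
vertices. Criticality forces $u$ to have a neighbor of the wrong color,
and this neighbor is almost detached from $N(v)$. For the lower bounds,
we take a dense multipartite graph with a rigid coloring and attach a
sparse device which forces one monochromatic edge in it, at a freely
chosen place.

Some of our ingredients have earlier sources. Luo, Ma and Yang
\cite[Lemma~2.1]{LMY} found private neighbors for the common
neighborhood of two vertices, and our Lemma~\ref{key2} extends this to
almost the whole neighborhood of one vertex. The gadget in
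Lemma~\ref{gadget} is Toft's odd cycle, used in the manner of the clause
gadgets in NP-completeness proofs \cite{GJS}. Selecting an object by its
row and column is a familiar device, used for example in Chen's product
encoding \cite{Chen}. The gain over the Toft graph comes from letting
one auxiliary vertex serve all sides of the dense part at once.

\subsection{Notation}

All graphs are finite and simple. We write $N(v)$ and $d(v)$ for the
neighborhood and the degree of a vertex $v$, and $d(u,v)$ for the number
of common neighbors of $u$ and $v$. For disjoint vertex sets $A$ and
$B$, the number of edges inside $A$ is $e(A)$, and the number of edges
between $A$ and $B$ is $e(A,B)$. We put $[s]=\{1,\ldots,s\}$. A
\emph{coloring} is any assignment of colors to vertices, and it is
\emph{proper} if no edge is monochromatic. When $k$ is clear from the
context and $G$ is not $(k-1)$-colorable, an edge $e$ of $G$ is called
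\emph{critical} if $G-e$ is $(k-1)$-colorable. All asymptotic estimates
are uniform over the graphs under consideration.

\bigskip

Section~\ref{sec:aux} collects the lemmas that we need. The construction
behind Theorems~\ref{main1} and~\ref{main2} is given in
Section~\ref{sec:lower}, and Theorem~\ref{main3} is derived in
Section~\ref{sec:upper}.

\section{Preliminaries}\label{sec:aux}

We begin with the structure of a $4$-critical graph $G$ on $n$ vertices.
Put $m=n^{2/3}$. For every edge $uv$, fix a proper coloring
$\varphi_{uv}$ of $G-uv$ with the colors $0,1,2$. The vertices $u$ and
$v$ must receive the same color, which we take to be $0$. All their
other neighbors then have color $1$ or $2$.

Call the edge $uv$ \emph{rigid} if it lies in no triangle and if, after
exchanging the names of the colors $1$ and $2$ if necessary,
\begin{enumerate}[$(i)$]
\item at most $m$ vertices of $N(v)\setminus\{u\}$ have color $2$ under
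$\varphi_{uv}$, and
\item at most $m$ vertices of $N(u)\setminus\{v\}$ have color $1$ under
$\varphi_{uv}$.
\end{enumerate}
This notion is symmetric in $u$ and $v$. The next lemma plays the role
that the highly connected bipartite subgraph plays in \cite{FGKLPVV}.

\begin{lemma}\label{key1}
All but $o(n^2)$ edges of $G$ are rigid.
\end{lemma}

Triangles are handled by a theorem of Stiebitz:

\begin{theorem}[\cite{Stiebitz}]\label{triangles}
A $4$-critical graph on $n$ vertices has at most $n$ triangles.
\end{theorem}

\textbf{Proof of Lemma~\ref{key1}.} By Theorem~\ref{triangles}, at most
$3n$ edges lie in triangles.

For an ordered pair $(v,u)$ of adjacent vertices, let $\mu(v,u)$ be the
smaller of the numbers of vertices of colors $1$ and $2$ in
$N(v)\setminus\{u\}$ under $\varphi_{uv}$. Suppose that
$a,a'\in N(v)\setminus\{u\}$ have colors $1$ and $2$, respectively. Then
$v$ is the only common neighbor of $u$, $a$ and $a'$, because any other
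would see all three colors in $G-uv$. Hence the triple $(u,a,a')$
determines $v$, and
\[
\sum_{(v,u)}\mu(v,u)^2\le n^3 .
\]
So at most $n^3/m^2=n^{5/3}$ ordered pairs have $\mu(v,u)>m$.

Let $E_0$ be the set of non-rigid edges $uv$ that lie in no triangle and
satisfy $\mu(v,u)\le m$ and $\mu(u,v)\le m$. For such an edge, each of
the sets $N(v)\setminus\{u\}$ and $N(u)\setminus\{v\}$ has a color in
$\{1,2\}$ which appears on it at most $m$ times. These two colors
coincide, since $uv$ is not rigid. Every edge between the two sets has
an end of this color, so $uv$ lies in at most $2mn$ cycles of length
four.

By the Cauchy--Schwarz inequality, the graph $(V(G),E_0)$ has at least
$(2|E_0|/n)^4$ closed walks of length four. At most $2n^3$ of them are
not cycles. Therefore
\[
\left(\frac{2|E_0|}{n}\right)^4\le 2n^3+2|E_0|\cdot2mn=O(n^{11/3}),
\]
which gives $|E_0|=o(n^2)$. \qedbox

From Lemma~\ref{key1} we deduce that a typical neighborhood is almost
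completely non-adjacent to another set of nearly the same size.

\begin{lemma}\label{key2}
Let $0<\epsilon<1$ and let $n$ be sufficiently large. For all but at
most $\epsilon n$ vertices $v$ of $G$, there is a set
$F\subseteq V(G)\setminus N(v)$ such that
\begin{enumerate}[$(i)$]
\item $d(v)-\epsilon n\le|F|\le d(v)$, and
\item every vertex of $F$ has at most $m+1$ neighbors in $N(v)$.
\end{enumerate}
\end{lemma}

Its proof uses the triangle removal lemma of Ruzsa and Szemer\'edi:

\begin{theorem}[\cite{RS}]\label{removal}
For every $\eta>0$ there is a $\xi>0$ such that every graph on $N$
vertices with at most $\xi N^3$ triangles has a set of at most
$\eta N^2$ edges meeting all of its triangles.
\end{theorem}

\textbf{Proof of Lemma~\ref{key2}.} If $d(v)<\epsilon n$, we may take
$F=\emptyset$. Call an ordered pair $(v,u)$ \emph{usable} if
$d(v)\ge\epsilon n$ and $uv$ is a rigid edge. Whenever we consider such
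a pair, the colors of $\varphi_{uv}$ are named as in the definition of
rigidity.

Let $(v,u)$ be usable. Then $u$ has a neighbor of color $1$, since
otherwise recoloring $u$ with $1$ would give a proper $3$-coloring of
$G$. Fix such a neighbor $w(v,u)$. It is not in $N(v)$, because $uv$
lies in no triangle. Its neighbors in $N(v)\setminus\{u\}$ have color
$2$, so it has at most $m+1$ neighbors in $N(v)$. It remains to make the
map $u\mapsto w(v,u)$ injective by discarding few pairs.

Call $(v,u,u')$ a \emph{collision} if $u\ne u'$, both $(v,u)$ and
$(v,u')$ are usable, and $w(v,u)=w(v,u')$. Consider $\varphi_{uv}$ for a
collision. The vertex $u'$ is adjacent to $v$ and to $w(v,u)$, so it has
color $2$. Thus every common neighbor $z\ne v$ of $u$ and $u'$ has color
$1$. The two conditions in the definition of rigidity now give
\begin{equation}\label{eq:coll}
d(u,u')\le m+1,\qquad\mbox{and}\qquad d(z,v)\le m+1
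\mbox{ for every such }z .
\end{equation}

We claim that each ordered pair $(u,u')$ belongs to at most $2/\epsilon$
collisions $(v,u,u')$. Otherwise, take $t=\lfloor2/\epsilon\rfloor+1$ of
the corresponding vertices $v$. Each has degree at least $\epsilon n$,
and by (\ref{eq:coll}) any two have at most $m+1$ common neighbors.
Together they would have at least $t\epsilon n-t^2(m+1)>n$ neighbors,
which is impossible.

Now form a tripartite graph $\Gamma$ on three copies of $V(G)$, writing
$x_i$ for the $i$-th copy of $x$. Join $v_1$ to $u_2$ and to $u_3$
whenever $uv\in E(G)$. Join $u_2$ to $u'_3$ whenever $u\ne u'$ and
$d(u,u')\le m+1$. Then $\Gamma$ has at most $n^2(m+1)=o(n^3)$ triangles,
so by Theorem~\ref{removal} some set $Z$ of $o(n^2)$ edges meets all of
them. Discard a usable pair $(v,u)$ if $v_1u_2\in Z$, or if
$v_1u_3\in Z$, or if there is a collision $(v,u,u')$ with
$u_2u'_3\in Z$. By the claim, we discard at most
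$2|Z|/\epsilon=o(n^2)$ pairs. By (\ref{eq:coll}), each collision
$(v,u,u')$ gives a triangle $v_1u_2u'_3$ of $\Gamma$, so at least one of
$(v,u)$ and $(v,u')$ is discarded.

For $v$ with $d(v)\ge\epsilon n$, let $F(v)$ be the set of vertices
$w(v,u)$, where $(v,u)$ ranges over the usable pairs that remain. These
vertices are distinct. By Lemma~\ref{key1}, the sum of the non-negative
numbers $d(v)-|F(v)|$ over all such $v$ is $o(n^2)$. Hence only $o(n)$
of them exceed $\epsilon n$. \qedbox

We turn to the tools for Theorems~\ref{main1} and~\ref{main2}. Here the
colors are $0,1,\ldots,p$, where $p\ge2$. Our graphs contain a clique of
order $p+1$, called the \emph{palette}, and we name the colors so that
its $c$-th vertex has color $c$. To give a vertex the \emph{list} $L$
means to join it to the palette vertices whose colors are not in $L$.
The following lemma lets us forbid any prescribed pattern of colors at a
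small cost.

\begin{lemma}\label{gadget}
Let $y_1,\ldots,y_t$ be vertices outside the palette, and let
$c_1,\ldots,c_t$ be colors. One can add at most $3t+1$ new vertices, and
some edges incident with them, so that the following holds. A coloring
of the old vertices extends to one with no monochromatic new edge if and
only if some $y_j$ has a color different from $c_j$.
\end{lemma}

\textbf{Proof.} If $c_j\ne0$, add a vertex $z_j$ with list $\{0,c_j\}$
and join it to $y_j$. If $c_j=0$, put $z_j=y_j$. Next add an odd cycle
$w_1w_2\cdots w_{2t+1}$. For $j\in[t]$, give $w_{2j-1}$ the list
$\{0,1,2\}$ and join it to $z_j$. Give the other vertices of the cycle
the list $\{1,2\}$.

If every $y_j$ has color $c_j$, then every $z_j$ must have color $0$.
Only the colors $1$ and $2$ are left for the odd cycle, so there is no
extension.

Suppose instead that the set $J$ of indices $j$ for which $y_j$ does not
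have color $c_j$ is non-empty. Give each new vertex $z_j$ the color
$c_j$ if $j\in J$, and the color $0$ otherwise. Now $z_j$ has color $0$
exactly when $j\notin J$. Give color $0$ to the pairwise non-adjacent
vertices $w_{2j-1}$ with $j\in J$. The rest of the cycle is a union of
paths, which we color properly with $1$ and $2$. \qedbox

The last lemma shows that it suffices to produce many critical edges,
and that we need not control the exact number of vertices.

\begin{lemma}\label{pad}
Let $k\ge4$. Suppose that $G$ has at most $n-k-1$ vertices, is not
$(k-1)$-colorable, and has at least $M$ critical edges. Then
$f_k(n)\ge M$.
\end{lemma}

\textbf{Proof.} A minimal subgraph $H$ of $G$ that is not
$(k-1)$-colorable is $k$-critical, and it contains every critical edge
of $G$. There are $k$-critical graphs of every order at least $k+2$ (see
\cite{JT,Toft}), so we can choose one, $H'$, of order $n-|V(H)|+1$.
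Delete an edge $xy$ from $H$ and an edge $x'y'$ from $H'$, identify $x$
with $x'$, and add the edge $yy'$. This is Haj\'os's construction
\cite{Hajos}, which produces a $k$-critical graph from two $k$-critical
graphs (see \cite{JT}). The result has $n$ vertices and
$|E(H)|+|E(H')|-1\ge M$ edges. \qedbox

\section{Proofs of Theorems~\ref{main1} and~\ref{main2}}\label{sec:lower}

One construction gives both theorems. Let $p\in\{2,3\}$, put $k=p+2$,
and use the colors $0,1,\ldots,p$.

\textbf{Proof.} For each integer $s\ge2$ we build a graph $G_s$,
starting from the palette and proceeding in three stages. We then count
its vertices and edges, and check its coloring properties.

\textbf{Stage I (the dense part):} Take $(p+1)s$ disjoint sets of
vertices, called \emph{blocks}. Each block is an $s\times s$ array of
vertices, called \emph{sources}. Give each block a \emph{type} in
$\{0,1,\ldots,p\}$, so that there are $s$ blocks of each type, and order
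the blocks of type $0$ linearly.

A \emph{cell} is a pair $(B,i)$, where $B$ is a block and $i\in[p]$ is
different from the type of $B$. For every cell $(B,i)$ and every source
$x\in B$, add a vertex $a_i(x)$ with list $\{0,i\}$ and join it to $x$.
These $s^2$ vertices are the \emph{targets} of the cell. Note that if
$x$ has color $i$, then $a_i(x)$ is forced to have color $0$.

Two cells $(B,i)$ and $(B',j)$ are \emph{linked} if $B\ne B'$ and
$i\ne j$, with one exception:
\begin{itemize}
\item[$(*)$] if $B$ and $B'$ both have type $0$ and $B$ precedes $B'$,
then $(B,1)$ is not linked to any cell of $B'$.
\end{itemize}
For each pair of linked cells, add all $s^4$ edges between their
targets. We call these edges \emph{heavy}.

\textbf{Stage II (the guards):} For each row of each block, add $p-1$
vertices joined to all the sources of that row. For each column of each
block, add one vertex joined to all the sources of that column. These
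vertices are the \emph{guards} of the row or column.

\textbf{Stage III (the selector):} A \emph{command} is a triple
$(B,i,c)$, where $(B,i)$ is a cell and $c\in[p]\setminus\{i\}$. We add
two \emph{panels} of \emph{switches}, each switch being a vertex with
list $\{0,1\}$. A panel consists of three families: one switch for each
command, one for each row index $r\in[s]$, and one for each column index
$\ell\in[s]$. A switch is \emph{on} if it has color $0$. Using
Lemma~\ref{gadget} once for each pattern of colors involved, we forbid
the following:
\begin{enumerate}[(F1)]
\item All the switches of one of the six families have color $1$.
\item The command $(B,i,c)$ is on in the first panel, the command
$(B',j,c')$ is on in the second, and the cells $(B,i)$ and $(B',j)$ are
not linked.
\item The command $(B,i,c)$ and the row index $r$ are on in the same
panel, and the guards of row $r$ of $B$ do not carry exactly the $p-1$
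colors outside $\{i,c\}$.
\item The command $(B,i,c)$ and the column index $\ell$ are on in the
same panel, and the guard of column $\ell$ of $B$ does not have color
$c$.
\end{enumerate}
This completes the description of $G_s$.

\medskip

\textbf{Counting.} There are $(p+1)s^3$ sources. For each $i\in[p]$
there are $ps$ cells with second coordinate $i$, so there are $p^2s^3$
targets. Stage II adds $O(s^2)$ vertices. There are $O(s)$ commands, so
Stage III forbids six patterns of length $O(s)$ and $O(s^2)$ patterns of
bounded length. Hence
\begin{equation}\label{eq:vertices}
|V(G_s)|=(p^2+p+1)s^3+O(s^2).
\end{equation}
There are $\binom p2(ps)^2$ pairs of cells with different second
coordinates. Of these, $O(s)$ pairs share a block, and $(p-1)\binom s2$
pairs are excluded by $(*)$. The number of heavy edges is therefore
\begin{equation}\label{eq:edges}
\frac{(p-1)(p^3-1)}2\,s^6-O(s^5).
\end{equation}

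\textbf{Claim 1:} \emph{$G_s$ is not $(p+1)$-colorable.}

Suppose that it has a proper coloring. By (F1), we can choose a command
$(B,i,c)$, a row index $r$ and a column index $\ell$ which are on in the
first panel. Let $x$ be the source in row $r$ and column $\ell$ of $B$.
By (F3), the guards of its row exclude every color outside $\{i,c\}$. By
(F4), the guard of its column excludes $c$. So $x$ has color $i$, and
$a_i(x)$ has color $0$.

In the same way, the second panel gives a command $(B',j,c')$ and a
source $x'\in B'$ such that $a_j(x')$ has color $0$. By (F2), the cells
$(B,i)$ and $(B',j)$ are linked. Thus $a_i(x)a_j(x')$ is a monochromatic
edge, a contradiction.

\medskip

\textbf{Claim 2:} \emph{Every heavy edge is critical.}

Let $a_i(x)a_j(x')$ be a heavy edge, with $x\in B$ and $x'\in B'$. Then
$B\ne B'$ and $i\ne j$. By symmetry we may assume that if exactly one of
the two blocks has type $0$, then it is $B$, and that if both have type
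$0$, then $B$ precedes $B'$. Choose $c$ and $c'$ as follows.
\begin{itemize}
\item \textbf{Case 1:} Neither block has type $0$. Let $c$ and $c'$ be
the types of $B$ and $B'$.
\item \textbf{Case 2:} Only $B$ has type $0$. Let $c=j$, and let $c'$ be
the type of $B'$.
\item \textbf{Case 3:} Both blocks have type $0$. Let $c=1$ and $c'=i$.
Note that $i\ne1$, by $(*)$.
\end{itemize}
In every case, $(B,i,c)$ and $(B',j,c')$ are commands. We now define a
coloring of $G_s$ in which $a_i(x)a_j(x')$ is the only monochromatic
edge.

\emph{Sources.} Give $x$ the color $i$, and the other sources in its row
the color $c$. Give $x'$ the color $j$, and the other sources in its row
the color $c'$. All remaining sources get color $0$.

\emph{Guards.} The guards of the row of $x$ get the $p-1$ colors outside
$\{i,c\}$. The column of $x$ contains only the colors $0$ and $i$, and
its guard gets color $c$. Each other column of $B$ contains only the
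colors $0$ and $c$, and its guard gets color $i$. Treat $B'$ in the same
way, with $x',j,c'$ in place of $x,i,c$. Every remaining guard is
adjacent only to sources of color $0$, apart from the gadgets of Stage
III, and it gets color $1$.

\emph{Switches.} In the first panel, turn on exactly the command
$(B,i,c)$ and the row and column indices of $x$. In the second panel,
turn on exactly the command $(B',j,c')$ and the row and column indices
of $x'$. None of (F1)--(F4) occurs. By Lemma~\ref{gadget}, the coloring
extends to all the gadgets without creating a monochromatic edge.

\emph{Targets.} Give a target $a_h(y)$ the color $0$ if the source $y$
has color $h$, and the color $h$ otherwise. This respects the lists and
the edges between sources and targets.

Only the heavy edges are left to check. The ends of a heavy edge have
lists $\{0,h\}$ and $\{0,h'\}$ with $h\ne h'$, so the edge is
monochromatic only if both ends have color $0$. The targets of color $0$
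are $a_i(x)$, $a_j(x')$, and some targets of $(B,c)$ and $(B',c')$, if
these pairs are cells. No two cells of the same block are linked, so it
is enough to compare cells of $B$ with cells of $B'$.

In Case 1, neither $(B,c)$ nor $(B',c')$ is a cell. In Case 2, the pair
$(B',c')$ is not a cell, and $(B,c)=(B,j)$ is not linked to $(B',j)$. In
Case 3, the cell $(B,c)=(B,1)$ is linked to no cell of $B'$ by $(*)$,
and $(B',c')=(B',i)$ is not linked to $(B,i)$. So in each case
$a_i(x)a_j(x')$ is the only monochromatic edge, which proves Claim 2.

\medskip

Given a large $n$, let $s$ be the largest integer with
$|V(G_s)|\le n-k-1$. By (\ref{eq:vertices}), we have
$s^3=n/(p^2+p+1)-O(n^{2/3})$. Since $p^3-1=(p-1)(p^2+p+1)$, the two
claims, Lemma~\ref{pad} and (\ref{eq:edges}) give
\[
f_{p+2}(n)\ge\frac{(p-1)^2}{2(p^2+p+1)}\,n^2-O(n^{5/3}).
\]
The coefficient of $n^2$ equals $1/14$ for $p=2$, and $2/13$ for $p=3$.
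\qedbox

\section{Proof of Theorem~\ref{main3}}\label{sec:upper}

We apply Lemma~\ref{key2} to a vertex of almost maximum degree.

\textbf{Proof.} Let $0<\epsilon<1$, and let $G$ be a $4$-critical graph
on $n$ vertices, where $n$ is large. It suffices to show that
$|E(G)|\le\left(\frac17+3\epsilon\right)n^2$.

Let $Q$ be the set of at most $\epsilon n$ vertices for which the
conclusion of Lemma~\ref{key2} fails. Choose a vertex $v\notin Q$ whose
degree $\Delta$ is largest among the vertices outside $Q$. Put $A=N(v)$,
let $F$ be the set given by Lemma~\ref{key2}, and let
$T=V(G)\setminus(A\cup F)$. Then
\[
|A|=\Delta,\qquad |F|\le\Delta,\qquad |T|\le n-2\Delta+\epsilon n .
\]

Every vertex of $T\setminus Q$ has degree at most $\Delta$. Hence the
number of edges with an end in $T$ is at most
\[
\Delta|T|+n|Q|\le\Delta(n-2\Delta)+2\epsilon n^2 .
\]
Each edge inside $A$ forms a triangle with $v$, so $e(A)\le n$ by
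Theorem~\ref{triangles}. By Lemma~\ref{key2}$(ii)$, we have
$e(A,F)\le n(n^{2/3}+1)$. By Theorem~\ref{triangles} again, $G[F]$
becomes triangle-free after at most $n$ edges are deleted, so Mantel's
theorem gives $e(F)\le\Delta^2/4+n$. Adding these four estimates, we
obtain
\[
|E(G)|\le\Delta n-\frac74\Delta^2+2\epsilon n^2+O(n^{5/3}).
\]
Finally,
\[
\Delta n-\frac74\Delta^2
=\frac{n^2}7-\frac74\left(\Delta-\frac{2n}7\right)^2\le\frac{n^2}7 ,
\]
and the required bound follows for large $n$. \qedbox

\end{document}
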